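\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}

\title{KPZ scaling limit of the ballistic deposition model\\ with V-shaped blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
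We study ballistic deposition on $\Z$ in discrete time, with blocks that have a V-shaped underside and i.i.d.\ light-tailed heights. The opening $p$ of the V measures the amount of lateral sticking, and $p=0$ is random deposition. For every $p>0$ and every height law whose hazard rate is bounded above and below, we prove that the model converges to the directed landscape. In particular, a flat interface has GOE Tracy--Widom fluctuations of size $t^{1/3+o(1)}$. The model is also known as solid-on-solid last passage percolation. Neither its stationary measures nor its limit shape are known explicitly, and no parameter is assumed small.
\end{abstract}

\section{Introduction}

A one-dimensional interface that grows by local rules, spreads laterally and is driven by light-tailed noise is expected to belong to the KPZ universality class. Its height should then fluctuate on the scale $t^{1/3}$, and its scaling limit should be described by the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. For lattice models, the published proofs known to us concern exactly solvable systems, perturbations of them \cite{QS,DZ}, or degenerate regimes such as thin rectangles \cite{BS,BM}.

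Ballistic deposition \cite{Vold}, in which falling blocks stop at their first contact with the interface, is a standard example with no known solvable structure. Rigorous results include a hydrodynamic limit \cite{Sep}, a logarithmic lower bound on the variance \cite{Pen}, the existence of a stationary state \cite{Cha} and a recent linear upper bound on the variance \cite{Sud}. For related percolation models, strict convexity and differentiability of limit shapes were obtained only this year \cite{OAI,JRS}.

Comets, Dalmau and Saglietti \cite{CDS} mixed ballistic deposition with random deposition, in which the columns grow independently. For block heights with tail index below $2$, they showed that every fixed positive amount of sticking leads to the same scaling limit. They conjectured \cite[Conjecture 1.1]{CDS} that for light-tailed heights every fixed positive amount of sticking leads to the KPZ class.

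We prove this statement for a lattice model in which the sticking comes from the shape of the blocks. In its last passage formulation, it is the zero-temperature solid-on-solid polymer of Huse and Henley \cite{HH}. We do not treat the nearest-neighbour model with Poisson clocks of \cite{CDS}; see Remark \ref{rem:open}.

The key tool is an exact integration by parts formula, obtained by translating the interface one column at a time. It expresses covariances of heights through a positive local quantity attached to the place where two optimal paths split. We show that this quantity is asymptotically independent of the macroscopic picture, which makes the stationary interface Brownian at large scales. We then show that the invariance of Brownian motion forces the Fredholm determinant of \cite{MQR}.

Several ideas have precursors. Gu and Quastel \cite{GQ} combined Gaussian integration by parts with Stein's method to reprove the invariance of Brownian motion for the KPZ equation. Comparing solutions with different slopes goes back to work on solvable models such as \cite{BCS}. Our decoupling across scales is in the spirit of \cite{Kes,GPS}, and our coalescence argument is related to \cite{BHS,DEP}. The exponential identity in Section \ref{sec:ident} is a relative of the one in \cite{EJS}.

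Section 2 introduces the model and its limit, and Section 3 states the results. Section 4 gives the last passage representation. Section 5 reduces the theorems to four propositions, which are proved in Sections 6 to 9.

\section{Description of the models}

\subsection{The ballistic deposition model}

At each integer time, a block of height $\eta(x,t)$ falls above each site $x\in\Z$. Its underside is a V with slopes $\pm1/p$, and it stops when the V touches the interface. Thus
\[
h(x,t+1)=\eta(x,t)+\max_{y\in\Z}\Big\{h(y,t)-\frac{|x-y|}{p}\Big\},\qquad h(\cdot,0)\equiv0 .
\]
We call $p$ the \emph{sticking parameter}. For $p=0$ the columns grow independently and have Gaussian fluctuations. The heights $\eta(x,t)$ are i.i.d.\ with distribution function $F$.

\medskip\noindent\textbf{Assumption (F).} $F$ has a density on $[0,\infty)$, and the hazard rate $F'/(1-F)$ lies between two positive constants.
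\medskip

Such laws are weakly dense among all laws on $[0,\infty)$.

\subsection{The directed landscape}

The directed landscape $\cL(y,s;x,t)$, $s<t$, is the random continuous function constructed in \cite{DOV}. For an initial profile $B$, the process $\mathfrak h_t(x)=\sup_y[B(y)+\cL(y,0;x,t)]$ is the KPZ fixed point. It preserves Brownian motion of variance $2$ up to a height shift. For $B\equiv0$ one has $\P(\mathfrak h_1(0)\le r)=F_{\rm GOE}(4^{1/3}r)$. Its transition probabilities are recalled in Section \ref{sec:ident}.

We use the following consequence of \cite[Theorem 1.2]{DZ}. Let $\cM(y,s;x,t)$ be defined for dyadic times and continuous in space. Suppose that it satisfies the reverse triangle inequality and is independent over disjoint time intervals. Suppose also that $\sup_y[B(y)+\cM(y,s;\cdot,t)]$ has the law of $\mathfrak h_{t-s}$ whenever $B$ is finite at only finitely many points. Then $\cM$ is the restriction of a directed landscape.

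\section{Main results}

Let $v(\theta)$ be the growth speed of the interface started from $\theta x$, and put $v=v(0)$ and $\phi(\theta)=v(\theta)-v$. We shall see that $\phi$ is even, convex and positive away from $0$. For large $t$, define $H_t$ and $X_t$ by
\[
t\,\phi(1/H_t)=H_t,\qquad X_t=H_t^2 .
\]
Let $L(y,s;x,t)$ be the passage time of Section 4. Up to the first and last step, it is the height at $(x,t)$ grown from a seed at $(y,s)$. Integer parts are omitted throughout.

\begin{theorem}\label{thm:main}
Let $p>0$ and assume \textup{(F)}. Then $H_t$ is regularly varying with index $1/3$, and there is $\sigma\in(0,\infty)$ such that, as $n\to\infty$,
\[
\frac1{H_n}\Big[L\Big(\frac{2X_n}{\sigma^2}y,\frac{ns}{\sigma^4};\frac{2X_n}{\sigma^2}x,\frac{nt}{\sigma^4}\Big)-\frac{vn(t-s)}{\sigma^4}\Big]\overset d\longrightarrow\cL(y,s;x,t).
\]
The convergence holds jointly for finitely many pairs $s<t$, locally uniformly in $(y,x)$.
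\end{theorem}

\begin{corollary}\label{cor:goe}
For the flat interface and every $r\in\R$,
\[
\lim_{t\to\infty}\P\Big(\frac{h(0,t)-vt}{(\sigma^2/2)^{2/3}H_t}\le r\Big)=F_{\rm GOE}(r).
\]
\end{corollary}

The constant $\sigma$ is identified by our second result.

\begin{theorem}\label{thm:bm}
As $t\to\infty$, the interface $h(\cdot,t)-h(0,t)$ converges in law to a process $h_\infty$. As $N\to\infty$, the process $N^{-1/2}h_\infty(N\,\cdot)$ converges to two-sided Brownian motion of variance $\sigma^2$.
\end{theorem}

\begin{remark}\label{rem:open}
Two questions remain open. First, we do not show that the slowly varying function $t^{-1/3}H_t$ converges; this amounts to $\phi(\theta)\sim c\theta^2$. Second, the proof uses that a lateral step has bounded cost. This fails for the model of \cite{CDS}, whose interface has arbitrarily high cliffs.
\end{remark}

\section{Last passage percolation representation}

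Multiplying all heights by $p$, we may assume $p=1$. Constants $c,C$ depend only on $F$ unless indicated.

A \emph{path} from $(y,s)$ to $(x,t)$ visits one site $(\gamma_r,r)$ in each row $s\le r<t$. Its weight is $\sum_r\eta(\gamma_r,r)$ minus the total variation of the sequence $y,\gamma_s,\dots,\gamma_{t-1},x$. Let $L(y,s;x,t)$ be the maximal weight. Its law is invariant under translations and under reflections of space and of time.

Write $(\mathsf Tg)(x)=\max_y[g(y)-|x-y|]$. A \emph{solution} is a sequence of $1$-Lipschitz profiles with
\[
A_{t+1}=\mathsf T\big(A_t+\eta(\cdot,t)\big),\qquad\text{that is,}\qquad A_t(x)=\max_y[A_0(y)+L(y,0;x,t)] .
\]
For $|\theta|<1$, let $A^\theta$ be the solution with $A^\theta_0(y)=\theta y$. Then $h(x,t+1)=A^0_t(x)+\eta(x,t)$.

Replacing two paths by their minimum and maximum gives, for fixed times,
\begin{equation}\label{eq:monge}
L(y;x)+L(y';x')\ge L(y;x')+L(y';x)\qquad(y\le y',\ x\le x').
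\end{equation}
Hence a nondecreasing difference of two solutions stays nondecreasing. Also, let $x<x'$, and suppose that an optimal path of $A'$ to $x$ starts weakly to the right of an optimal path of $A$ to $x'$. Then
\begin{equation}\label{eq:sandwich}
A_t(x')-A_t(x)\le A_t'(x')-A_t'(x).
\end{equation}

Fix a final time $T$. A \emph{terminal function} is a map $B:\Z\to[-\infty,\infty)$ with nonempty support $\{B>-\infty\}$ and $B(x)\le-(1-o(1))|x|$. It defines the functional $G=\max(A_T+B)$. The \emph{defect} of a path is $G$ minus its weight, including its initial and terminal values.

Suppose that the support of $B_1$ lies weakly to the left of that of $B_2$. Put
\[
B_{i,t}(y)=\max_x[L(y,t;x,T)+B_i(x)],\qquad D_t=B_{2,t}-B_{1,t}.
\]
By \eqref{eq:monge}, $D_t$ is nondecreasing. Give the site $(x,t)$ the \emph{label} $D_{t+1}(x)$, and give an endpoint $x$ the label $B_2(x)-B_1(x)$. Labels do not increase along optimal continuations for $B_1$, and do not decrease along those for $B_2$.

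A site $c$ is a \emph{$K$-split site} of the pair if there are two paths through $c$, with defects at most $K$ for $G_1$ and $G_2$ respectively, whose next sites have different labels. Let $\cS_K$ be the set of such sites. Let $\kappa(c)$ be the minimum over $i=1,2$ of the best value for $G_i$ through $c$ minus the best value avoiding $c$.

\section{General outline of the proofs}

The \emph{sweep} $\Gamma(A)$ of a profile $A$ is the piecewise linear curve of profiles from $A$ to $A(\cdot-1)$ defined as follows. As $z$ runs from $-\infty$ to $\infty$, its $z$-th segment moves the value at $z$ from $A(z)$ to $A(z-1)$.

Fix $x$ and put $G_0=A_T(x)$. Let $G_1,\dots,G_m$ have terminal functions each supported weakly to the right of $x$ (put $\epsilon_i=1$) or weakly to the left of $x$ (put $\epsilon_i=-1$). Let $\Phi=f(G_1,\dots,G_m)$, where $f$ is locally Lipschitz and $f,\nabla f$ have sufficiently small exponential growth. Given the block heights, all these are functions of the profile at any one time. Let $\Phi^{(x)}$ be the average of $\Phi$ over the $x$-th segment of $\Gamma(A_T)$.

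\begin{proposition}\label{prop:ibp}
For $A=A^\theta$,
\begin{equation}\label{eq:ibp}
\E\big[(A_T(x)-A_T(x-1))\,\Phi^{(x)}\big]+\E\int_{\Gamma(A_0)}\Phi\,dG_0=\sum_{i=1}^m\epsilon_i\,\E\int\partial_if\,dN_i .
\end{equation}
Here $N_i=\sum_cN_{i,c}$ is a sum of positive measures on $\R^m$ over the $K_0$-split sites of the pair $(G_0,G_i)$, where $K_0$ is an absolute constant. The measure $N_{i,c}$ is supported within $C+\kappa(c)^+$ of $(G_1,\dots,G_m)$. Its mass $n(c)$ depends only on the pair, and $n(c)\le C(1+\kappa(c)^+)$.
\end{proposition}

Along $\Gamma(A_0)$, the value $G_0$ moves monotonically by $-\theta$. So the second term vanishes when $\theta=0$. For the pair $A_T(x),A_T(x')$ we write $N(x,x')=\sum_cn(c)$.

The increments of $A^0$ are bounded, so their laws have Ces\`aro limit points in time. Fix one, and call the resulting process, defined for all $t\in\Z$, the \emph{stationary solution}. Its law is invariant under spatial translations and reflection.

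Once the speed $v$ has been constructed, we subtract it from all block heights, so that $v(\theta)=\phi(\theta)$. Consider a time slab of duration between $\ell$ and $3\ell$, and a centre $z$. Write $H=H_\ell$, $X=X_\ell$ and $I_R=[z-RX,z+RX]$. The weights in the slab are \emph{$R$-tame} if:
\begin{itemize}
\item[(T1)] every path in $I_{8R}$, over any part of the slab, has weight at most $R^{3/4}H-|x-y|/H$, where $y,x$ are its endpoints;
\item[(T2)] every point of $I_{4R}$, at any time of the slab, is reached from the bottom by a path in $I_{8R}$ of weight at least $-R^{3/4}H$.
\end{itemize}
The bottom profile $A_{\rm bot}$ is $R$-tame if it oscillates by at most $R^{3/4}H$ on $I_{8R}$. The system is \emph{$R$-regular} if both are $R'$-tame for all dyadic $R'\ge R$. For $R$ large and $r=R+|x-z|/X$, regularity implies
\begin{equation}\label{eq:reg}
\begin{gathered}
|A_t(x)-A_{\rm bot}(z)|\le Cr^{3/4}H,\\
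\text{a path to $(x,t)$ of defect at most $uH$ stays within $C(r^{3/4}+u)X$ of $x$.}
\end{gathered}
\end{equation}
To see this, apply (T1) before and after the farthest point of the path, and compare with (T2).

\begin{proposition}\label{prop:apriori}
There is $a>0$ such that the following hold for large $t$.
\begin{itemize}
\item[(a)] $\phi>0$ away from $0$, and $cK^a\le H_{Kt}/H_t\le CK^{1/2-a}$ for $K\ge1$. For small $\theta>0$,
\[\|A^\theta_t(0)-t\phi(\theta)\|_2\le C/\theta+C\sqrt{t\phi(\theta)/\theta}.\]
\item[(b)] $\E e^{\lambda(A^\theta_s(x)-A^\theta_s(0)-\theta x)}\le e^{C\lambda^2|x|}$ for all $s,x,\theta$ and all $|\lambda|\le c$.
\item[(c)] The weights of a slab fail to be $R$-tame with probability at most $Ce^{-R^c}$.
\item[(d)] For each $R$, the functions $H_t^{-1}L(yX_t,0;xX_t,t)$ are tight in $C([-R,R]^2)$. Their sup norm exceeds $u$ with probability at most $C_Re^{-u^c}$.
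\item[(e)] \textup{(Factorization.)} For all $R,\e$ there is $\rho>0$ such that, for large $t$ and with probability at least $1-\e$, the function $L(y,0;x,t)$ is the sum of a function of $y$ and a function of $x$ on $\{|y|\le RX_t,\ |x|\le\rho X_t\}$.
\end{itemize}
\end{proposition}

The central step is the following decoupling.

\begin{proposition}\label{prop:dec}
There is $\sigma>0$ with the following property. Consider the stationary solution at time $0$. Let $x_n/X_n$ and $x_n'/X_n$ converge to distinct limits, and let $\Phi_n$ be a fixed bounded Lipschitz function of finitely many variables $(A_0(yX_n)-A_0(0))/H_n$. Then
\[
\E[\Phi_nN(x_n,x_n')]-\tfrac12\sigma^2\,\E\Phi_n\longrightarrow0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:bm}]
By (b), (c), (e) and \eqref{eq:reg}, the flat and stationary solutions have the same increments on a fixed interval at time $t$, with probability tending to one. This gives the first claim.

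The same facts show that, with probability close to one uniformly in $T$, all paths of bounded defect to two given points have equal labels at some bounded depth below $T$. No split site then lies deeper. By Lemma \ref{lem:split} below, the deeper sites contribute little to \eqref{eq:ibp}, so the identity passes to the stationary solution.

Take $\Phi=\exp\big(i\lambda\sum_jk_jA_0(x_jX_n)/H_n\big)$ with $\sum_jk_j=0$, and sum \eqref{eq:ibp} over $x$ between $0$ and $x_jX_n$. The difference $\Phi^{(x)}-\Phi$ is $O(1/H_n)$, and it is constant between consecutive points $x_lX_n$. By (b), it contributes $O(1)$. Replacing $\partial_lf$ by its value at $(G_1,\dots,G_m)$ also costs $O(1)$, by Lemma \ref{lem:split}. Proposition \ref{prop:dec} and dominated convergence now give
\[
\E\Big[\frac{A_0(x_jX_n)-A_0(0)}{H_n}\Phi\Big]=\frac{i\lambda\sigma^2}{2}\sum_lk_l\big(|x_l|-|x_l-x_j|\big)\E\Phi+o(1).
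\]
In the limit, this is the differential equation in $\lambda$ for the Brownian characteristic function. Tightness follows from (b).
\end{proof}

Let $L_n$ be $L$ with heights measured in units of $H_n$, space in units of $2\sigma^{-2}X_n$ and time in units of $n$. By (d), $L_n$ has subsequential limits at dyadic times.

\begin{proposition}\label{prop:ident}
Every subsequential limit of $L_n$ has the law of $\cL(y,a_*s;x,a_*t)$ for some $a_*\in(0,\infty)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:goe}]
In such a limit, a profile of slope $\theta$ grows at speed $a_*\theta^2/4$. Apply (a) at time $Kn$, and let $n\to\infty$ and then $K\to\infty$. Along the subsequence,
\[
\frac n{H_n}\,\phi\Big(\frac{\sigma^2\theta}{2H_n}\Big)\longrightarrow\frac{a_*\theta^2}4 .
\]
For $\theta=2\sigma^{-2}$ the left side equals $1$. Hence $a_*=\sigma^4$, whatever the subsequence. The display then shows that $\phi$ is regularly varying at $0$ with index $2$, so $H_t$ has index $1/3$. The corollary follows because \eqref{eq:reg} confines the optimal starting point to a compact set.
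\end{proof}

\section{Proof of Proposition \ref{prop:ibp}}

We also record upper and lower bounds on the measures $N_i$.

\subsection{The identity}

Let $\Psi_t=\E\int_{\Gamma(A_t)}\Phi\,dG_0$. The left side of \eqref{eq:ibp} is $\Psi_0-\Psi_T$. We follow $\Psi$ through one time step. All sums converge, since the range of relevant sites has all moments.

\emph{Adding the blocks does not change $\Psi$.} Compare the $z$-th segments of $\Gamma(A)+\eta$ and $\Gamma(A+\eta)$. The coordinates other than $z$ have the same joint law. Given them, the integral is the difference of a primitive at the two ends of the segment. In both cases, each end is independent of the other coordinates, with the law of $A(z)+\eta$ and of $A(z-1)+\eta$ respectively.

\emph{The operator $\mathsf T$.} Write $\mathsf T=\mathsf T^-\mathsf T^+$, where $\mathsf T^+g(x)=\max_{y\le x}[g(y)-(x-y)]$ and $\mathsf T^-$ is its mirror image. Let $g=A_t+\eta$ and $\bar g=\mathsf T^+g$. Define the profile $P_z(S,Q)$ to equal $\bar g(y-1)$ for $y<z$, to equal $S$ at $z$, and to equal
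\[
\max\Big\{Q-(y-z-1),\ \max_{z<y'\le y}[g(y')-(y-y')]\Big\}\qquad\text{for }y>z .
\]
Put $q(S)=\max(g(z+1),S-1)$ and $S_z=\max(g(z),\bar g(z-2)-1)$. Then:
\begin{itemize}
\item the $z$-th segment of $\Gamma(\bar g)$ is $P_z(S,q(\bar g(z)))$, with $S$ going from $\bar g(z)$ to $\bar g(z-1)$;
\item the $z$-th segment of $\mathsf T^+\Gamma(g)$ is $P_z(S,q(S))$, with $S$ going from $S_z$ to $\bar g(z-1)$.
\end{itemize}
Let $\mathcal C_z$ be the arc $P_z(S,q(S))$ with $S$ going from $S_z$ to $\bar g(z)$. The arc $P_z(\bar g(z-1),Q)$, with $Q$ going from $q(\bar g(z))$ to $q(\bar g(z-1))$, is $\mathcal C_{z+1}$ reversed. These arcs telescope, and therefore
\[
\Gamma(\bar g)-\mathsf T^+\Gamma(g)=\sum_z\partial\,\Omega_z .
\]
Here the \emph{cell} $\Omega_z$ is the region between the line $Q=q(\bar g(z))$ and the curve $Q=q(S)$, for $S$ between $\bar g(z)$ and $\bar g(z-1)$. Since $q$ is nondecreasing, its boundary is oriented counterclockwise in the $(S,Q)$ plane, whichever of $\bar g(z)$ and $\bar g(z-1)$ is larger.

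By Stokes' formula, $\Psi$ changes by $\sum_{z,i}\E\iint_{\Omega_z}\partial_if\,dG_i\wedge dG_0$. Almost everywhere, each $dG_j$ is $dS$, $dQ$ or $0$. If one functional of a pair uses $S$ and the other uses $Q$, then by \eqref{eq:monge} the left one uses $S$. So $dG_i\wedge dG_0$ is $0$ or $-\epsilon_i\,dS\wedge dQ$. The operator $\mathsf T^-$ gives the same sign, because reflection reverses both the sweep and the order of the pair. We obtain \eqref{eq:ibp}, with $N_i$ the image under $(G_1,\dots,G_m)$ of the area on $\{dG_i\wedge dG_0\ne0\}$.

\emph{Locality.} Assign $\Omega_z$ to the site $c$ of row $t$ from which $\max(\bar g(z),\bar g(z-1))$ is attained. Call $d=\max(\bar g(z),\bar g(z-1))-S$ the \emph{depth} of a point of the cell. Moving one vertex of a path by one site shows that, on the cell, each $G_j$ differs from its true value by an amount in $[-d-C,C]$.

Where $dG_i\wedge dG_0\neq0$, the left functional prefers $S$ to $Q$, so $Q\le S+1$. Thus both optimal routes in the cell can be started from $c$ in the true system, with a gain of at least $d-C$. They then have bounded defect. Their next sites have different labels, since otherwise the two routes would be tied. So $c$ is a $K_0$-split site.

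The depth exceeds $1$ only for $\mathsf T^+$ with $c=(z,t)$. In that case, paths avoiding $c$ lose a bounded amount in the cell, whence $d\le C+\kappa(c)^+$. This gives the claim on the support.

\emph{The level formula.} Call the left and right members of the pair $G_1,G_2$. For $s\in\R$ put $G^s=\max(G_1+s,G_2)$. Call a site \emph{left} if its label is less than $s$, and \emph{right} otherwise. Along a sweep, the form $\1\{G_2-G_1<s\}\,\psi(G^s)\,dG^s$ equals $\psi(G^s)\,dG^s$ on the segments of left sites, and it vanishes on the others. Let $V^-_t(s)$ and $V^+_t(s)$ be the values of $G^s$ when exactly the left sites have been swept, before and after applying $\mathsf T$. By Stokes' formula,
\begin{equation}\label{eq:level}
\begin{gathered}
\text{the image of the area of step $t$ under $(s,V)=(G_2-G_1,G_2)$}\\
\text{is Lebesgue measure on }\{V^-_t(s)<V<V^+_t(s)\}.
\end{gathered}
\end{equation}
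On the part assigned to $c$, both $G_1$ and $G_2$ equal their true values minus $d+O(1)$. Hence $n(c)\le C(1+\kappa(c)^+)$. \qed

\subsection{Upper and lower bounds}

\begin{lemma}\label{lem:split}
There is $\lambda_0>0$ such that the following holds for every $K\ge2$, every initial profile and every pair. If $\log g$ is $\lambda_0$-Lipschitz in each block height, then
\[
\E\Big[g\sum_{c\in\cS_K}e^{\lambda_0\kappa(c)}\Big]\le C_K\,\E[g;\,\cS_K\ne\emptyset],\qquad \E|\cS_K|^2\le C_K\,\P(\cS_{3K+1}\neq\emptyset).
\]
The same holds if only the sites of a given region are counted, conditionally on the heights outside it.
\end{lemma}

\begin{proof}
At most one $K$-split site has $\kappa>K$. Indeed, suppose that a site $c'$ in a later row has $\kappa(c')>K$. Then from any earlier site on a path of defect at most $K$, the optimal continuations for both functionals pass through $c'$. So all such sites have the label of $c'$.

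Now condition on all heights except $\eta(c)$. Then $\kappa(c)=\eta(c)-u_0$ for a threshold $u_0\ge-2$. If $c\in\cS_K$, then $\eta(c)\ge u_0-K$, and $c$ remains in $\cS_K$ when $\eta(c)$ is changed to any value above $u_0$. By (F), the integral of $ge^{\lambda_0\kappa}$ over $\eta(c)\ge u_0-K$ is at most $C_K$ times the integral of $g$ over $K<\kappa(c)\le K+1$. Summing over $c$ gives the first bound.

For the second, raise $\eta(c)$ by $2K+1$. This costs a bounded factor in probability, and it turns $K$-split sites into $(3K+1)$-split sites. So $\E|\cS_K|^2\le C_K\E|\cS_{3K+1}|$, and the first bound applies.
\end{proof}

Now assume that the two supports are disjoint. Among the paths through left sites of row $t$, take the least defect for $G^s$. Do the same for right sites, and let $J_s(t)$ be the larger of the two numbers. It is nonincreasing in $t$, and $J_s(T)=|G_2-G_1-s|$. Let $\mu\le1/2$ be the Lebesgue measure of $\{s:J_s(0)\ge\frac14>J_s(T-1)\}$.

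\begin{lemma}\label{lem:lower}
For $g\ge0$ and $G=(G_1,\dots,G_m)$, the measure $N$ of the pair satisfies
\[\E\int g\,dN\ge c\,\E\Big[\mu\inf_{|\zeta|\le C}g(G+\zeta)\Big].\]
\end{lemma}

\begin{proof}
Fix $s$, and suppose that $J_s(t)\ge\frac14>J_s(t+1)$ with $t\le T-2$. Then a path of defect less than $1/4$ changes side after some site $(y,t)$. Let $x_1$ and $x_2$ be the best left and right successors of $y$. Their values $u_1,u_2$, as paths through $y$, are both within $1/4$ of $G^s$.

Raise $\eta(y,t)$ by $20$. Raise the heights at $x_1$ and $x_2$ by $5$ and $5\pm\frac12$, so that $u_1-u_2\in(-\frac34,-\frac14)$ if $x_1>y$, and $u_1-u_2\in(\frac14,\frac34)$ otherwise. In the new configuration there are three cases.
\begin{itemize}
\item If $x_1>y$, then $y$ and $y+1$ are right sites, $V^-_t=u_2$ and $V^+_t\ge u_1+1$.
\item If $x_2\le y$, then both are left sites, $V^-_t=u_1-1$ and $V^+_t\ge u_2$.
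\item If $x_1\le y<x_2$, then $y$ is left and $y+1$ is right. The sweep erases the value at $y$, so $V^-_t\le u_2-1$, while $V^+_t\ge u_2$.
\end{itemize}
In each case $V_t^+-V_t^-\ge1/4$, and the top part of this interval has bounded depth. Given $s$ and $t$, the three modified sites can be read from the new configuration. By (F), the modification costs a bounded factor. Sum over $t$, integrate over $s$ and use \eqref{eq:level}.
\end{proof}

\subsection{First consequences}

Let $w>0$ be a function of at most three terminal functionals, with $\log w$ Lipschitz of constant $\lambda_w\le c$. Write $\P_w$ for the law with density $w/\E w$.

\begin{lemma}\label{lem:cons}
\begin{itemize}
\item[(i)] For $A=A^\theta_T$ and $|\lambda|\le c$,
\[\E_we^{\lambda(A(y)-A(x)-\theta(y-x))}\le e^{C|\lambda|(|\lambda|+\lambda_w)|y-x|}.\]
\end{itemize}
For the stationary solution at a fixed time, \textup{(i)} holds with $\theta=0$, and moreover:
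\begin{itemize}
\item[(ii)] For every $u$, $\liminf_{b\to\infty}\P(A(b)-A(0)\ge u\sqrt b)>0$.
\item[(iii)] Let $I,I'$ be intervals whose lengths and mutual distance are of order $b$, and let $\lambda_w=O(b^{-1/2})$. Then, uniformly in $B$,
\[\P_w\big(|\max_I(A+B)-\max_{I'}(A+B)|\le\e\sqrt b\,\big)\le C\e+o(1)\qquad(b\to\infty).\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $Y$ be the centred increment and $\Phi=we^{\lambda Y}$. At each site between $x$ and $y$, cut the terminal functions into a left and a right part, and apply \eqref{eq:ibp}. The sweeps at times $0$ and $T$ change $\log\Phi$ by $O(|\lambda|+\lambda_w)$. With Lemma \ref{lem:split}, this gives $|\E[Y\Phi]|\le C(|\lambda|+\lambda_w)|y-x|\,\E\Phi$. Integrate in $\lambda$. This also proves Proposition \ref{prop:apriori}(b).

Next, fix two terminal functions supported in an interval of length $O(b)$, at distance of order $b$. We claim that, for the flat solution,
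\begin{equation}\label{eq:mu}
\limsup_{T\to\infty}\E[\tfrac12-\mu]\le Ce^{-cb}.
\end{equation}
If $J_s$ crosses $1/4$ in the last step, then $A_T$ has slope $\pm1$, up to a bounded error, over a length at least $cb$ starting from one of the supports. By (i), this has probability at most $Ce^{-cb}$.

It remains to treat the levels with $J_s(0)<1/4$. For these, each row $t$ contains a left and a right site of defect less than $1/4$. Fix $\theta>0$.

Suppose first that both sites are farther than $1/\theta$ from the boundary between left and right. Then $s$ lies between the two values of $G_2-G_1$ obtained by adding $\pm\theta y$ to row $t$. By monotonicity and translation invariance, these values differ by $O(\theta b)$ in mean.

Otherwise, row $t$ contains a $K$-split site with $K=K(\theta)$. By Lemma \ref{lem:split}, the mean number of such rows is at most $C_\theta$. Averaging over $t$, the levels in question have mean measure at most $C\theta b+C_\theta/T$. This proves \eqref{eq:mu}.

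(ii) Take $\Phi=e^{\lambda Y}$ with $Y=A(b)-A(0)$ and $\lambda=u/\sqrt b$. Sum \eqref{eq:ibp} over $0<x<b$. All terms on the right are nonnegative, and $\Phi^{(x)}$ does not depend on $x$. Lemma \ref{lem:lower} and \eqref{eq:mu} give $\E[|Y|\Phi]\ge cu\sqrt b\,\E\Phi$ for large $b$. Since $u$ is arbitrary, the claim follows from (i), the Cauchy--Schwarz inequality and symmetry.

(iii) Let $Y$ be the right maximum minus the left one. Let $f$ increase from $0$ to $1$, with slope $1/(4\e\sqrt b)$ on $[-2\e\sqrt b,2\e\sqrt b]$. Take $\Phi=wf(Y)$ and sum \eqref{eq:ibp} over the middle third of the gap. The left side is $O(\sqrt b\,\E w)$ by (i). So are the terms that differentiate $w$, by Lemma \ref{lem:split}. The terms that differentiate $f$ are nonnegative. By Lemma \ref{lem:lower} and \eqref{eq:mu}, their sum is at least $c\e^{-1}\sqrt b\,\E w\,[\P_w(|Y|\le\e\sqrt b)-o(1)]$.
\end{proof}

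\section{Proof of Proposition \ref{prop:apriori}}

\subsection{Fluctuations}

For a convex function $g$, write $g[\theta,\delta]=g(\theta+\delta)+g(\theta-\delta)-2g(\theta)$. Let $V_t(\theta)=\E A^\theta_t(0)$, which is even and convex, and let $Y_t^\theta(x)=A^\theta_t(x)-\theta x-V_t(\theta)$. Let $\delta_t(\theta)$ be the largest $\delta\le(1-|\theta|)/2$ with $\delta V_t[\theta,\delta]\le1$.

\begin{lemma}\label{lem:fluct}
Put $\delta=\delta_t(\theta)$.
\begin{itemize}
\item[(i)] $\|Y_t^\theta(0)\|_q\le Cq/\delta$ for $q\ge1$.
\item[(ii)] For some deterministic $m$, all paths to $x$ of defect at most $K_0$ start within $\Xi(x)$ of $x+m$, where $\|\Xi(x)\|_q\le Cq/\delta^2$.
\item[(iii)] $v(\theta)=\lim V_t(\theta)/t$ exists, and $0\le tv(\theta)-V_t(\theta)\le C/\delta$.
\item[(iv)] If $\delta'\le(1-|\theta|)/2$ and $t\delta'v[\theta,\delta']\le M$, then $\delta\ge\delta'/C_M$.
\end{itemize}
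\end{lemma}

\begin{proof}
Let $M_q=\sup_\theta\delta_t(\theta)\|Y^\theta_t(0)\|_q$. It is finite, because for fixed $t$ the norm grows only logarithmically as $|\theta|\to1$. By convexity, $\delta_t(\theta\pm\delta/2)\ge\delta/2$.

If a path of defect at most $K_0$ starts at $y$, then $\pm\delta y/2\le A_t^{\theta\pm\delta/2}(x)-A_t^\theta(x)+K_0$. This gives (ii), with $\|\Xi\|_q\le C(1+M_q)/\delta^2$.

Apply \eqref{eq:ibp} to $\Phi=f(Y)$, where $Y=Y_t^\theta(0)$ and $f(y)=y(C^2q^2+y^2)^{q-1}$, and sum over $x\le0$. By spatial mixing, the main terms sum to $\E[Yf(Y)]$. For $x<0$ we have $\Phi^{(x)}=\Phi$. The error in the sweep at time $0$ vanishes, and there is no split site, unless the starting points for $x$ and $0$ interlace. This requires $|x|\le\Xi(x)+\Xi(0)$. Lemma \ref{lem:split} and H\"older's inequality give
\[
\|Y\|_{2q}^2\le Cq^2+Cq\sum_{x\le0}\P\big(2\Xi(0)\ge|x|\big)^{1/q}\le Cq^2+Cq\|\Xi\|_{2q}.
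\]
Hence $M_{2q}^2\le Cq^2+CqM_{2q}$, which proves (i) and (ii).

The optimal starting point for a later slab is independent of the earlier slab, so $V_t$ is superadditive in $t$. Conversely, by (b), $A^\theta_T(y)\le A_T^\theta(m)+\theta(y-m)+\delta|y-m|/2+\zeta$ for all $y$, with $\E\zeta\le C/\delta$. Evolving the right side for time $t$ and using (i) at $\theta\pm\delta/2$ gives $V_{T+t}(\theta)\le V_T(\theta)+V_t(\theta)+C/\delta$. This proves (iii).

Finally, if $\delta<\delta'$, then $\delta'/\delta^2\le V_t[\theta,\delta']\le M/\delta'+C/\delta$. This proves (iv).
\end{proof}

If $\phi$ vanished near $0$, then $Y^0_t$ would be bounded in $L^2$, contradicting Lemma \ref{lem:cons}(ii). So $\phi>0$ away from $0$, and $H_t\uparrow\infty$. Convexity gives $H_{Kt}\le\sqrt K H_t$. Moreover $\delta_t(0)\asymp1/H_t$: the lower bound is (iv), and the upper bound follows from (iii) at $\theta=1/H_t$.

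From now on $v=0$. In the next three lemmas, $t$ is large, $H=H_t$ and $X=X_t$.

\subsection{Nondegeneracy}

\begin{lemma}\label{lem:deficit}
$V_t(0)\le-cH$.
\end{lemma}

\begin{proof}
Let $Z(x)$ be the optimal starting point for $A_t^0(x)$. We claim that, with probability at least $c$,
\begin{equation}\label{eq:cand}
L(y,0;0,t)\ge A^0_t(0)-CH\quad\text{for some }y\in Z(0)+[cX,CX].
\end{equation}
Granting this, start the slab from an independent stationary profile $A$, whose mean growth is $0$. Starting at $Z(0)$ yields mean growth $V_t(0)$. By Lemma \ref{lem:cons}(ii), starting at $y$ is better by $H$ with probability at least $c$. The lemma follows.

To prove the claim, put $\delta=\delta_t(0)$ and $m(\theta)=V_t(\theta)-V_t(0)$, so that $m(\delta)=1/(2\delta)$. There is $\theta\in[\delta,2\delta]$ with $\delta_t(\theta)m(\theta)\ge1/8$. Otherwise $m$ would double between $\theta$ and $\theta+1/(8m(\theta))$, and it would blow up before $2\delta$.

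For this $\theta$, the variable $A^\theta_t(0)-A^0_t(0)-\theta Z(0)$ is nonnegative. It has mean $m(\theta)$ and, by Lemma \ref{lem:fluct}, $L^2$ norm $O(m(\theta))$. So, with probability at least $c_1$, the optimal starting point $y$ for $A^\theta_t(0)$ satisfies $y\ge Z(0)+cX$. It always satisfies $A^0_t(0)-L(y,0;0,t)\le2\delta(y-Z(0))$.

Put $x_i=iRX$ and $Z_i=Z(x_i)$, with $R$ so large that $\P(Z_1-Z_0\notin[X,2RX])<c_1/16$. If $Z_0+cX\le y<Z_1$ has probability at least $c_1/2$, we are done. Otherwise, with probability at least $c_1/2$, we have $Z_k\le y<Z_{k+1}$ for some $k\ge1$. Put $d_i=A^0_t(x_i)-L(Z_{i+1},0;x_i,t)\ge0$. Repeated use of \eqref{eq:monge} gives
\[
\sum_{i<k}d_i\le A^0_t(0)-L(y,0;0,t)\le2\delta(Z_{k+1}-Z_0).
\]
Apply the maximal ergodic inequality to $Z_{i+1}-Z_i$, and then to $\1\{d_i\le CH\}$. It yields $\P(d_0\le CH)\ge c_1/8$ for a large $C$. So \eqref{eq:cand} holds with $y=Z_1$.
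\end{proof}

\begin{lemma}\label{lem:tail}
For every $W$, $\liminf_{t\to\infty}\P(A^0_t(0)\ge WH)>0$.
\end{lemma}

\begin{proof}
Otherwise $Y=A^0_t(0)/H$ has a subsequential limit in law with finite right endpoint $M$.

This limit is not constant. If it were, then by (b) every path crossing $K$ consecutive slabs within distance $O(X)$ would have weight at most $KV_t(0)+o(H)$. For large $K$ this contradicts Lemma \ref{lem:deficit}, since $V_{Kt}(0)\ge-C\sqrt KH$. So we can fix $\e,c_2>0$ with $\P(Y\ge M-3\e)\le1-c_2$ along the subsequence.

Fix $K$ and a large $\lambda$. Put $f(y)=e^{\lambda\min(y,M+1)}$, and let $\P_f$ be the law tilted by $f(Y)$. Consider $x<0$ with $|x|/X\in[K/2\lambda,K/\lambda]$. By (b), the event $A_t^0(x)\le A_t^0(0)-\e H$ has probability at most $e^{-c\e^2\lambda/K}$. Also $\E f(Y)=e^{\lambda M-o(\lambda)}$. So for large $\lambda$, the event $A_t^0(x)\ge(M-2\e)H$ has $\P_f$-probability close to one.

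If $J_s(0)<1/4$ for some $s$, there are disjoint paths of bounded defect to $0$ and to $x$. By the BK inequality, this has $\P_f$-probability at most $1-c_2/2$. As before, a crossing in the last step is negligible. Summing \eqref{eq:ibp} over $x\le0$ and using Lemma \ref{lem:lower}, we get
\[
\E_fY-\E Y\ge c\,c_2\cdot\frac{KX}{\lambda}\cdot\frac{\lambda}{H^2}-o(1)=c\,c_2K-o(1).
\]
The left side is at most $M+C$. This is absurd for large $K$.
\end{proof}

\begin{lemma}\label{lem:corner}
For every $M\ge1$ there is $K$ such that $v[\theta,1/(MH)]\ge H/(Kt)$ whenever $0\le\theta\le M/H$ and $t\phi(\theta)\le MH$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:fluct}, at all times $t'\le Kt$, the variable $A_{t'}^\theta(x)-\theta x-t'\phi(\theta)$ is $O_M(H)$ in $L^2$, and optimal starting points fluctuate by $O_M(X)$. The same holds with time reversed.

Divide $[0,Kt]$ into $K$ slabs. For each $j$, choose a point $x_j$ at the top of slab $j$ such that the maximizer $x'$ of $L(x_j,jt;x',Kt)-\theta x'$ is $O_M(X)$ in $L^2$. Call slab $j$ \emph{high} if it is crossed by a path of weight at least $WH$ from some $y\ge x_j$ to $x_j$. These events are independent. By Lemma \ref{lem:tail} and symmetry, they have a common probability at least $c_W$.

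Given slab $j$, the parts below and above it are independent of it. So, with conditional probability at least $0.99$, they obey the bounds above with a constant $C_M$. For $K\gg1/c_W$, it follows that with probability at least $1/2$ some high slab has this property. Concatenating the three paths gives
\[
\max_{|x'|\le C_MX}\big[A^\theta_{Kt}(x')-\theta x'-Kt\phi(\theta)\big]\ge(W-C_M)H .
\]
For large $W$, this contradicts (b) and the $L^2$ bound.
\end{proof}

\subsection{Conclusion of the proof}

\emph{Part (a).} Lemma \ref{lem:corner} at $\theta=0$ gives $\phi(2\delta)\le C\phi(\delta)$ for small $\delta$. It can then be applied at $\theta=2/H$, where it gives $\phi(3\delta)\ge(3+c)\phi(\delta)$. These two inequalities imply the bounds on $H_{Kt}/H_t$. The last claim is Lemma \ref{lem:fluct} with $\delta'=\min\{\theta,(t\phi(\theta)/\theta)^{-1/2}\}$, which also gives exponential tails on that scale.

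\emph{Part (c).} Cut a time interval into dyadic intervals, at most two of each length $t$. On one of them, the weight of a path plus $|x-y|/H_\ell$ is at most the larger of the values $A^{\theta}_t(x)-\theta x$ for $\theta=\pm1/H_\ell$, started afresh on that interval. These have mean at most $(t/\ell)H_\ell$ and exponential tails on the scale $H_t$. By (a), (b) and a union bound, outside an event of probability $Ce^{-R^c}$ they are at most $cR^{3/4}(t/\ell)^{a/2}H_\ell$, for all dyadic intervals and all $x\in I_{8R}$. Summing gives (T1). For (T2), concatenate downwards the optimal paths for $A^0$ in these intervals. The same union bound controls their weights, and (T1) confines them.

\emph{Part (d).} Let $\theta=M/H_t$ and $b=t\phi(\theta)/\theta$, so that $b\ge cM^cX_t$. By (a), $A^\theta_t(x)-\theta x\ge\theta b/2$ except with probability $Ce^{-cM}$. Paths starting to the left of $x+2RX_t$ contribute at most $2\theta RX_t+A^0_t(x)$. So for $M\ge CR^C$, the optimal path starts to the right of the window.

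By \eqref{eq:sandwich}, on the window all increments of $L(y,0;\cdot,t)$ then lie between those of $A_t^{-\theta}$ and $A_t^\theta$. These are controlled by (b). Time reversal handles the variable $y$, and $L(Z(0),0;0,t)=A^0_t(0)$ fixes the level. Taking $M$ and $R$ to be small powers of $u$ gives the tail bound.

\emph{Part (e).} Let $\gamma$ be the optimal path between the left ends of the two intervals, and $\gamma'$ the one between the right ends. If they share a site, then all intermediate optimal paths use it, and $L$ factorizes. Fix a large $N$. Let $t'=\delta t$, and cut $[t-t',t]$ into $N$ slabs. We let $\rho\to0$ first and then $\delta\to0$.

Let $A$ be the stationary solution. As in (d), the increments of $A_{t-t'}$ and of the profiles $L(y,0;\cdot,t-t')$ lie, on a large window, between those of $A^{\mp\theta}_{t-t'}$, where $\theta=O(1/H_t)$. The increments of $A^\theta-A^{-\theta}$ are nonnegative, with mean $2\theta=o(1/H_{t'})$. So all these profiles agree, up to constants and errors $o(H_{t'})$, on windows of size $O(X_{t'})$. By \eqref{eq:reg} and (d), the last portions of $\gamma$ and $\gamma'$ then have defect $o(H_{t'})$ for $A_t(0)$. By Lemma \ref{lem:cons}(iii), they are within $o(X_{t'})$ of each other at the top of each of the $N$ slabs.

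Condition on $\gamma$ and its weights. The optimality of $\gamma$ is a decreasing event in the other weights. By the Harris inequality, these are dominated by i.i.d.\ weights. Suppose that $\gamma'$ avoids $\gamma$. Then its weight in the $N$ slabs is dominated by a sum of $N$ independent maxima of $A^0_{t'/N}$ over intervals of length $o(X_{t'})$. By Lemma \ref{lem:deficit} and (b), this sum is at most $-cNH_{t'/N}\le-c\sqrt NH_{t'}$, except with probability $C/N$. But by (d), the weight of this portion of $\gamma'$ is $O(H_{t'})$ in probability. Letting $N\to\infty$ proves (e). \qed

\section{Proof of Proposition \ref{prop:dec}}

We work with the stationary solution and the pair $A_0(x_n),A_0(x_n')$, and write $\cS=\cS_{K_0}$. Let $\pi$ be the measure on pairs (environment, site) given by $\pi[g]=\E\sum_{c\in\cS}g(c)$. By Lemma \ref{lem:split}, $\E|\cS|^2\le C$. So a property has small $\pi$-measure as soon as it is unlikely to hold for any $c\in\cS$.

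By \eqref{eq:reg} and factorization, up to small $\pi$-measure the site $c$ lies at a depth between $n/K_1$ and $K_1n$, within $K_1X_n$ of the origin. The same facts show that the two optimal paths almost surely have a last common site, and this site belongs to $\cS$.

We first show that the environment around $c$ is tight at every large fixed scale $\ell$. We then show that, at bounded cost, it can be replaced by a standard one. Throughout, $H=H_\ell$, $X=X_\ell$, and $n$ is much larger than $\ell$.

\subsection{Polynomial tilts and atoms}

Consider a slab with top time $\tau$ and centre $z$, and a weight
\begin{equation}\label{eq:w}
w=(1+U^+/H')^{-q},\qquad U=G_1+G_2-2A_\tau(z)-\beta,\qquad H'\ge H.
\end{equation}
Here $G_i=\max(A_\tau+B_i)$, the data $B_1,B_2,\beta$ are arbitrary, and $q$ is a constant fixed below.

\begin{lemma}\label{lem:tilt}
Under $\P_w$, the system fails to be $R$-regular with probability at most $Ce^{-R^c}$. The same holds after resampling the slab over any given spatial interval. If an event $E$ depends only on the slab weights in $I_R$, then $\P_w(E)\le Ce^{-R^c}+CR^q\,\P(E)$.
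\end{lemma}

\begin{proof}
Replacing $H'$ by $RH'$ changes $w$ by a factor at most $R^q$, and makes $\lambda_w=O(1/(RH))$. So Lemma \ref{lem:cons}(i) and chaining show that the bottom profile is $R$-tame, except with $\P_w$-probability $Ce^{-R^c}$.

For dyadic $r$, let $\omega^r$ be the environment resampled in $I_r$, using independent new weights for different $r$. Call a dyadic $R$ \emph{bad} if one of the following fails to be $R$-tame: the original weights, the given resampled weights, or some $\omega^r$ with $r\le R$. This event has $\P$-probability at most $Ce^{-R^c}$, and it is independent of $\omega^{8R}$.

Suppose that $R$ is the largest bad radius, and that the bottom profile is tame at all larger radii. Then the original system and $\omega^{8R}$ are both $8R$-regular. By \eqref{eq:reg}, their top profiles differ by at most $CRH$ everywhere, so $w\le CR^qw(\omega^{8R})$. By independence, this case has $\P_w$-probability at most $CR^qe^{-R^c}$. If instead the bottom profile fails at a larger radius, the first paragraph applies. Summing over dyadic radii proves the first two claims. The same comparison proves the third.
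\end{proof}

By (c) and (d), passage times between points of a fixed window are computed inside $I_R$, except with probability $Ce^{-R^c}$. So the lemma shows that they remain tight and equicontinuous under $\P_w$.

The next lemma creates a narrow spike of prescribed height. We call $[-\rho X,\rho X]$ the \emph{core} and $[-2\rho X,2\rho X]$ the \emph{tube}.

\begin{lemma}\label{lem:atom}
Fix $W\ge1$ and $\rho,\e>0$. For large $\ell$, there is a law for the weights of a layer of duration at most $\e\ell$, with density at most $C(W,\rho,\e)$, which differs from the i.i.d.\ law only by changing weights in the core. With probability at least $1-\e$:
\begin{itemize}
\item[(i)] the best path crossing the layer inside the tube has weight within $\e H$ of $WH$;
\item[(ii)] every path in the tube that meets the core and has an endpoint on the side of the tube has weight at most $-H/\e$.
\end{itemize}
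The same duration can be used for all $W$ in a compact set.
\end{lemma}

\begin{proof}
Take $t=\delta\ell$ and $N$ of order $WH/H_t$, with $N>WH/H_t$. The layer consists of $N$ slabs of duration $t$. By (a), $Nt/\ell\to0$ as $\delta\to0$.

Starting from $0$, condition each slab in turn to contain a path of weight at least $H_t$ from the current point. Require this path to stay within $CX_t$ of its start and to move towards $0$. By Lemma \ref{lem:tail}, (c) and symmetry, this event has probability at least $c$. For small $\delta$ it involves only the core. Stop conditioning once the best weight in the tube reaches $WH$.

Each slab has a law with bounded density. By (c) and a union bound, with high probability every path in the tube within one slab has weight at most $H_t(\log N)^C-|x-y|/H_t$. Summing over slabs, a path that travels a distance $\rho X/2$ has weight at most $CWH(\log N)^C-c\rho NH/W$. This gives (ii).

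At the stopping time, the overshoot is $o(H)$ and the best path ends within $3\rho X/2$ of $0$. The rest of the layer is unconditioned, so by (c) it changes the best weight by $o(H)$. This gives (i).
\end{proof}

We call this \emph{planting an atom}. Suppose that the system before planting is $R$-regular, and that $\e$ is small in terms of $R$. Then a path that meets the core and leaves the tube is never close to optimal. To see this, cut it into excursions inside the tube, bounded by (ii), and pieces that avoid the core, bounded by (T1).

\subsection{Counting near-splittings}

For $\tau\in[-K_1n,0)$ and $z\in\Z$, let
\[
\beta=\max\{B_{1,\tau}(x)+B_{2,\tau}(x'):\ x,x'\in[z-X,z+X],\ D_\tau(x)<D_\tau(x')\}.
\]
This depends only on the rows from $\tau$ upwards. Let $U_\ell(\tau,z)$ and $w_\ell(\tau,z)$ be given by \eqref{eq:w} with this $\beta$ and $H'=H$. If there is no such pair $x,x'$, put $w_\ell=0$.

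\begin{lemma}\label{lem:count}
For a suitable $q$ and all large $\ell$,
\[\cN(\ell):=\frac1{\ell X_\ell}\sum_{\tau,z}\E\,w_\ell(\tau,z)\le C.\]
\end{lemma}

\begin{proof}
For fixed $n$, the supremum $\cN^*$ over large $\ell$ is finite, because $U_\ell$ grows linearly in $|z|-X$.

Suppose that $U_\ell\le2uH$, and choose $\ell'$ with $H_{\ell'}=uH$. Then $w_{\ell'}\ge3^{-q}$, and by (a), $\ell'X_{\ell'}\le Cu^{C_0}\ell X$. Take $q=C_0+1$ and sum over dyadic $u$. For some $u_0$, the event $\{U_\ell>u_0H\}$ contributes at most $\cN^*/2$ to $\cN(\ell)$.

Let $\Delta(t)$ be the least total defect of two paths, one for $G_1$ and one for $G_2$, that pass at time $t$ through points $x,x'$ with $D_t(x)<D_t(x')$. By the monotonicity of labels, $\Delta$ is nonincreasing in $t$. Let $E_{\tau,z}$ be the event that $\Delta(\tau)\le KH<\Delta(\tau-\ell)$ and that the optimal path for $G_1$ is within $KX$ of $z$ at time $\tau$. Then $\sum_{\tau,z}\P(E_{\tau,z})\le CK\ell X$. It therefore suffices to prove that, for some $K$,
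\begin{equation}\label{eq:marker}
\E[w_\ell;\,U_\ell\le u_0H]\le\tfrac14\E w_\ell+C\,\P(E_{\tau,z}).
\end{equation}

Resample the slab $[\tau-\ell,\tau]$ over a large interval around $z$, and plant an atom of height $W$ at its bottom, at $z$. By Lemma \ref{lem:tilt}, outside a set of $\P_w$-probability $1/8$, the original and resampled systems are $R$-regular.

Let $x_1,x_2$ attain $\beta$. Since $B_{i,\tau}\le G_i-A_\tau$ and $U_\ell\le u_0H$, regularity gives
\[
B_{i,\tau}(y)-B_{i,\tau}(x_i)\le C(R+|y-z|/X)^{3/4}H+u_0H .
\]
Measure values relative to $A_{\tau-\ell}(z)+B_{i,\tau}(x_i)$. Outside a further set of probability $1/8$, the following hold in the planted system, with $C_1$ independent of $W$ and $\rho$:
\begin{itemize}
\item paths that avoid the atom have value at most $C_1H$;
\item all paths have value at most $(W+C_1)H$;
\item by (d), some path through the atom to $x_i$ has value at least $(W-C_1)H$;
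\item for small $\rho$, passage times from the tube to a large window at time $\tau$ factorize, by (e) with time reversed.
\end{itemize}
So $\Delta(\tau)\le KH$ with $K$ independent of $W$ and $\rho$. For large $W$, all paths of defect at most $KH$ use the atom and pass through that window. By factorization, $D_{\tau-\ell}$ is constant on their positions. Thus $E_{\tau,z}$ occurs. The planted law has bounded density, which proves \eqref{eq:marker}.
\end{proof}

\subsection{The environment around a split site}

Partition space-time into $\ell\times X$ rectangles, with an independent uniform offset. Let $\tau$ be the top time and $z$ the centre of the rectangle containing $c$. Consider the slab $[\tau-2\ell,\tau+\ell]$.

\begin{lemma}\label{lem:tight}
The following hold under $\pi$, uniformly in large $\ell$.
\begin{itemize}
\item[(i)] The least $R$ for which the system is $R$-regular is tight. This remains true after resampling any interval determined by the rectangle.
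\item[(ii)] The functions $H^{-1}[B_{i,\tau}(z+yX)-B_{i,\tau}(z)]$ are tight in $C(\R)$. They are bounded above by a tight multiple of $1+|y|^{3/4}$.
\item[(iii)] For each $\e$ there are $R,\e_0$ such that $D_\tau(z+RX)-D_\tau(z-RX)\ge\e_0H$ outside a set of measure $\e$.
\end{itemize}
\end{lemma}

\begin{proof}
From $c$ start two \emph{arms}: paths of bounded defect for $G_1$ and $G_2$, whose labels differ at all later times. Suppose that the least dyadic radius of regularity is $R$. Then the arms stay in $I_{CR}$. So $w_{\ell'}(\tau+\ell,z)\ge R^{-C}$, where $X_{\ell'}=CRX$. By Lemmas \ref{lem:count} and \ref{lem:tilt}, for any property $\mathcal P$ of a rectangle,
\begin{equation}\label{eq:transfer}
\P(\text{some }c\in\cS\text{ lies in a rectangle with }\mathcal P)\le C\sum_{R\text{ dyadic}}R^C\min\big\{e^{-R^c},\ \sup_w\P_w(\mathcal P)\big\}.
\end{equation}
The supremum is over the weights \eqref{eq:w}. This gives (i).

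Along an arm, $B_i=G_i-A+O(1)$, and elsewhere $B_i\le G_i-A$. With \eqref{eq:reg}, this gives the upper growth bound at times $\tau$ and $\tau+\ell$, relative to the value on the arm. By \eqref{eq:transfer}, the passage times across $[\tau,\tau+\ell]$ are tight and equicontinuous on compact windows. This gives (ii).

For (iii), let $x<x'$ be the positions of the arms at time $\tau$. Suppose first that $x'-x\le\rho X$. By Lemma \ref{lem:cons}(i) and \eqref{eq:transfer}, we may assume that $A_\tau$ oscillates by at most $\rho^{1/2-1/(2q)}H$ over distances $2\rho X$ in $I_R$. Choose $\ell'$ with $X_{\ell'}=2\rho X$, so that $\ell'\le2\rho\ell$. Then $w_{\ell'}(\tau,z')\ge c\sqrt\rho$ for all $z'$ within $\rho X$ of $x$. By Lemma \ref{lem:count}, the mean number of times $\tau$ with this property is at most $C\ell'/\sqrt\rho$. The probability that one of them is a grid time is at most $C\sqrt\rho$.

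Suppose next that $x'-x>\rho X$ and $D_\tau(x')-D_\tau(x)\le\e_0H$. Then both points have defect at most $2\e_0H$ for $G_1$. By Lemma \ref{lem:cons}(iii) and \eqref{eq:transfer}, this has small measure if $\e_0$ is small in terms of $\rho$ and $R$.
\end{proof}

\subsection{Regeneration}

We use two bounded \emph{marks} $\xi(c)$. The first is the indicator that $c$ is the last common site of the two optimal paths. The second is $n_u(c)$, the part of $n(c)$ that comes from depths at most $u$. Both marks, and the set $\cS$ itself, are determined by the paths of bounded defect.

Fix $\e>0$. Let $\ell_k=\Lambda^k$, with $\Lambda$ a large constant. Take nested partitions of space-time, with a uniform offset, into \emph{tiles} $Q$ of duration $\ell_k$ and width of order $R_1X_{\ell_k}$. The \emph{box} of $Q$ is obtained by tripling its width and doubling its duration downwards. By (a), the boxes around $c$ are nested. Let $\cG_k$ be generated by the offset, the $k$-th tile of $c$, and the environment $o$ outside its box. The $\sigma$-fields $\cG_k$ increase as $k$ decreases.

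\begin{lemma}\label{lem:regen}
There are $R_1$, $m$, $p_0>0$ and $C_\e$ such that the following holds for all large $k$. There is a number $r_k$, depending only on $k$, $\e$ and the mark, and a set of \emph{good} pairs $(Q,o)$ whose complement has $\pi$-measure at most $C\e$. For each good pair there are:
\begin{itemize}
\item a law $\Q$ for the weights in the box, whose density is at most $C_\e$ and depends only on a layer at the top of $Q$;
\item a union $Q^\circ\subset Q$ of tiles of level $k-m$, whose boxes avoid this layer;
\item a number $p\ge p_0$,
\end{itemize}
such that
\[
\E_\Q|\cS\cap Q^\circ|=p\,(1+O(\sqrt\e)),\qquad \E_\Q\sum_{c\in\cS\cap Q^\circ}\xi(c)=p\,(r_k+O(\sqrt\e)).
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$, and let $\tau$ be the top of $Q$. The constants are chosen in the order
\[
(R,\e_0,C_2),\quad R_1,\quad \delta,\quad \e_1,\quad \e_2,\quad R',\quad \delta',\quad (\rho,W),\quad m .
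\]
Call $(Q,o)$ good if there is $z$, with $I_{2R}$ inside the spatial range of $Q$, such that:
\begin{itemize}
\item $D_\tau$ increases by at least $\e_0H$ across $I_R$;
\item $B_{i,\tau}-B_{i,\tau}(z)$ is bounded by $C_2H$ on $I_{2R}$, and it obeys the growth bound of Lemma \ref{lem:tight}(ii) with constant $C_2$;
\item $B_{i,\tau}$ oscillates by at most $\e_2H$ over distances $4\rho X$ in $I_{2R}$;
\item with fresh weights in the box, the system on $[\tau-2\ell,\tau]$ is $R$-regular with probability at least $1-\e$, and $R'$-regular with probability at least $1-\e_2$.
\end{itemize}
Lemma \ref{lem:tight}, Markov's inequality and the random offset show that the constants can be chosen so that the other pairs have measure at most $C\e$.

\emph{The planted law.} Put $\ell'=\delta\ell$. By the pigeonhole principle, there are points $x_1$ and $x_2=x_1+X_{\ell'}$ in $I_{R+1}$ with
\[
g:=D_\tau(x_2)-D_\tau(x_1)\ge\e_1H,
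\]
where $\e_1$ depends only on $\e_0,R,\delta$. In a layer $[\tau',\tau]$, plant atoms at $x_1$ and $x_2$, of heights $W_1=W$ and $W_2=W+\zeta$. Here $\zeta$ is uniform on $[-C_3,C_3]$, with $C_3$ large in terms of $R$ and $C_2$. This defines $\Q$. Let $Q^\circ$ be the part of $Q$ below $\tau'-2\delta'\ell$, rounded to tiles of level $k-m$.

\emph{The standard system.} Extend the fresh weights below $\tau'$ independently to the whole line, and give them an independent stationary past. Consider the pair of endpoints $(x_1,\tau')$ and $(x_2,\tau')$, with split sites $\cS^*$. Up to translation, the law of this system depends only on $\ell'$. Put $r_k=\E\sum_{\cS^*}\xi/\E|\cS^*|$, and note that $1\le\E|\cS^*|\le C$.

By factorization, with probability at least $1-\e$, the set $\cS^*$ lies within depth $K\ell'$, for some $K=K(\e)$. By \eqref{eq:reg}, down to that depth the paths of bounded defect stay in a window of size $O_\e(X_{\ell'})$, and $\cS^*\subset Q^\circ$ if $\delta'$ is small. For small $\delta$, apply factorization again to the rest of the box, and use $R$-regularity. It shows that at depth $K\ell'$ the true and standard profiles differ by a constant on that window. Let $E_1$ be the event that all this holds. It has probability $1-O(\e)$, and it does not involve the layer.

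\emph{The effect of the atoms.} Outside an event of probability $O(\e_2)$, the following hold.
\begin{itemize}
\item By $R'$-regularity and the growth bound, for large $W$ every path of defect at most $H$ crosses the layer in one of the two tubes.
\item For small $\delta'$, at time $\tau''=\tau'-\delta'\ell$ such a path is within $X$ of the tubes.
\item For small $\rho$, passage times from that window to each tube factorize.
\end{itemize}
So the continuation values of these paths, from a point $y$ at time $\tau''$, are
\[
\max_{j=1,2}\big[L(y,\tau'';x_j,\tau')+W_{ij}\big],\qquad W_{ij}=B_{i,\tau}(x_j)+W_jH+O(\e_2H).
\]
Put $Y=A_{\tau'}(x_2)-A_{\tau'}(x_1)$, which is independent of $\zeta$. Up to errors $O(\e_2H)$, the functional $G_1$ prefers the first tube and $G_2$ prefers the second exactly when
\[
B_{2,\tau}(x_1)-B_{2,\tau}(x_2)<Y+\zeta H<B_{1,\tau}(x_1)-B_{1,\tau}(x_2).
\]
This interval has length $g$.

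If $Y+\zeta H$ is outside the interval by more than $C\e_2H$, all paths of bounded defect use the same tube. Their labels at time $\tau''$ agree, so $Q^\circ$ contains no $(3K_0+1)$-split site. If it is inside by more than $C\e_2H$ and $E_1$ holds, then between times $\tau'-K\ell'$ and $\tau''$ the paths of bounded defect are those of the standard system, with the same defects. In that case $\cS\cap Q^\circ=\cS^*$, with the same marks.

Put $p'=g/(2C_3H)$, and choose $\e_2\le\e\e_1/C_3$. Given the weights below $\tau'$ and given $E_1$, the value $Y+\zeta H$ is inside the interval with probability $p'(1+O(\e))$. The configurations covered by neither case have probability $O(\e p')$. By Lemma \ref{lem:split}, $\E_\Q|\cS\cap Q^\circ|^2\le Cp'$. So, by the Cauchy--Schwarz inequality, they contribute $O(\sqrt\e\,p')$. The lemma follows with $p=p'\,\E|\cS^*|$.
\end{proof}

\subsection{Conclusion of the proof}

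Let $M_k$ be the conditional expectation of $\xi$ under $\pi$, given $\cG_k$. This is a bounded reverse martingale, so $\sum_k\pi[(M_k-M_{k-m})^2]\le Cm$. Given a large $k_0$, we can therefore find $k\in[k_0,2k_0]$ with $\pi|M_k-M_{k-m}|\le C\sqrt{m/k_0}$. The same $k$ can be chosen for any two given systems.

Let $E$ be the event that the pair is good and $M_k>r_k+\e^{1/4}$. Let $\chi=\1_E\,\1\{c\in Q^\circ\}\,d\Q/d\P$. It is $\cG_{k-m}$-measurable and bounded by $C_\e$. For small $\e$, Lemma \ref{lem:regen} gives
\[
C_\e\,\pi|M_k-M_{k-m}|\ \ge\ \pi[\chi(M_k-\xi)]\ \ge\ \tfrac12p_0\e^{1/4}\sum_Q\P((Q,o)\in E)\ \ge\ c\,p_0\e^{1/4}\,\pi(E).
\]
The last step uses $\E[\,|\cS\cap Q|\mid o\,]\le C$, from Lemma \ref{lem:split}. The same argument applies to deviations below $r_k$. So for large $k_0$, we have $\pi|M_k-r_k|\le C\e^{1/4}$.

As $n\to\infty$, the box has bounded size, and with high probability its weights are $O(\log n)$. So $\Phi_n$ is $\cG_k$-measurable up to $o(1)$, and
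\[
\pi[\xi\Phi_n]=r_k\,\pi[\Phi_n]+O(\e^{1/4})+o(1).
\]
Take $\Phi_n=1$. Since $k$ can be taken common to two systems, the ratios $\pi[\xi]/\pi[1]$ form a Cauchy family. Hence there is a constant $r_\xi$ such that $\pi[\xi\Phi_n]-r_\xi\,\pi[\Phi_n]\to0$ for all $\Phi_n$.

For the first mark, $\pi[\xi\Phi_n]=\E\Phi_n$, and $r_\xi>0$ because $\pi[1]\le C$. Comparing with the second mark, $\E[\Phi_n\sum_cn_u(c)]$ is asymptotic to a constant multiple of $\E\Phi_n$. By Lemma \ref{lem:split}, we may let $u\to\infty$, and we call the limiting constant $\sigma^2/2$. The proof of Theorem \ref{thm:bm} does not use that $\sigma>0$. Positivity then follows from that theorem and Lemma \ref{lem:cons}(ii). \qed

\section{Proof of Proposition \ref{prop:ident}}\label{sec:ident}

Let $\cM$ be a subsequential limit of $L_n$. We work in the rescaled units, and $A$ now denotes a Brownian motion of variance $2$. By Theorem \ref{thm:bm} and \eqref{eq:reg}, $\cM$ and its time reversal preserve the increments of $A$ in law. The mean growth of $A$ is therefore additive in time. It is $O(\sqrt t)$ for large $t$, by (a)--(c), so it vanishes.

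\subsection{The determinant and the truncated slab}

We recall the formula of \cite{MQR}, in the form given in \cite[Section 1.1]{QR}. Fix $x_1<\dots<x_m$ and levels $g_i$. Let $B$ be upper semicontinuous, bounded above and supported in $[-R',R']$. For the KPZ fixed point started from $B$,
\[
\mathsf Q_s(B):=\P(\mathfrak h_s(x_i)\le g_i\ \forall i)=\det\big(1-\cK_0-\cK_s(B)\big)\quad\text{on }\textstyle\bigoplus_iL^2(g_i,\infty).
\]
The operator $\cK_0$ is bounded, strictly triangular and independent of $B$. The other term is
\[
\cK_s(B)=\int\nu(dY)\,\1\{Y\le B\text{ somewhere}\}\ V^+_s(Y(-R'))\otimes V^-_s(Y(R')).
\]
Here $\nu$ is the law of Brownian motion of variance $2$ with Lebesgue-distributed height, and
\[
V_s^\pm(y)(i,u)=\frac1{2\pi\mathrm i}\int_{\mathrm{Re}\,w=w_0}e^{sw^3/3-(R'\pm x_i)w^2+(y-u)w}\,dw .
\]
We keep $s$ in a compact subset of $(0,\infty)$ and take $w_0$ large. The integrand then decays like a Gaussian in $\mathrm{Im}\,w$. Both $V^\pm_s(y)$ and its derivative in $y$ have norm at most $Ce^{w_0y}$.

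For dyadic $\e$, let $r=\lim X_{\e n}/X_n$, passing to a further subsequence if needed. By (a), $c\e\le r\le C\e^c$. Put
\[
\kappa=1/100,\qquad b=r^{1-\kappa},\qquad d=r^{1/2-\kappa}.
\]
For $|x-y|\le b$, let $S(y,x)$ be the rescaled passage time over a slab of duration $\e$, computed with paths within $2b$ of $y$ and truncated to $[-d,d]$. Put $S=-\infty$ otherwise. Estimates below are understood after letting $n\to\infty$. We write $\approx$ for equality up to errors smaller than every power of $r$.

Let $A'(y)=\max_x[S(y,x)+A(x)]$. By \eqref{eq:reg}, on a compact set the truncation affects $A'$ with probability $\approx0$. So the increments of $A'$ are Brownian up to such errors, and $\E[A'(0)-A(0)]\approx0$.

\begin{lemma}\label{lem:step}
There is $\alpha=\alpha_\e\in[cr^{3/2},Cd^3]$ with the following property. Fix $R$ and $K$. Let $B\le K$ be supported in $[-R,R]$, and put $B'(x)=\max_y[B(y)+S(y,x)]$. Then, uniformly in $B$,
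\[
\E\,\mathsf Q_s(B')=\mathsf Q_{s+\alpha}(B)+O(r^{2-6\kappa}).
\]
\end{lemma}

\begin{proof}
Take $R'=R+1$.

\emph{The mean of the kernel.} Write $Y=y_0-A$ and integrate over $y_0$. Then $\cK_s(B)$ becomes a double contour integral, in which $B$ enters only through $k_B(w,w')/(w+w')$, where
\[
k_B(w,w')=\E\exp\big((w+w')\max(A+B)-wA(-R')-w'A(R')\big).
\]
We have $\max(A+B')=\max(A'+B)$. Consider
\[
\E\exp\big((w+w')\max(A'+B)-wA'(-R'-1)-w'A'(R'+1)\big)
\]
for $|w|,|w'|\le\log(1/r)$. It involves only increments of $A'$, so it is $\approx e^{w^2+w'^2}k_B(w,w')$. On the other hand, $S$ has finite range. So $A'(-R'-1)-A(-R')$ and $A'(R'+1)-A(R')$ are independent of each other and of the variables defining $k_{B'}$. By reflection symmetry, it follows that
\begin{equation}\label{eq:ejs}
k_B(w,w')\approx e(w)\,e(w')\ \E k_{B'}(w,w'),\qquad e(w):=e^{-w^2}\,\E e^{-w(A'(1)-A(0))}.
\end{equation}

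Take $B$ supported at $0$. At $w'=-w$, \eqref{eq:ejs} gives $e(w)e(-w)\approx1$. Differentiating in $w$ there, which Cauchy's estimates allow, gives
\[
-\frac{e'(w)}{e(w)}\approx m(w):=\E\Big[(A'(0)-A(0))\,e^{w(A(b)-A(-b))-2w^2b}\Big].
\]
The function $m$ is even, and it is $O(d)$ for $|w|\le1/d$. Also $m(0)\approx0$. So $m(w)=\alpha w^2+O(d^5(1+|w|)^4)$ for some $\alpha=O(d^3)$. Hence $\E k_{B'}$ equals $e^{\alpha(w^3+w'^3)/3}k_B$, up to $d^5$ times a polynomial in $|w|,|w'|$. The remaining parts of the contours contribute $\approx0$. Thus, in trace norm,
\begin{equation}\label{eq:mean}
\E\cK_s(B')=\cK_{s+\alpha}(B)+O(d^5).
\end{equation}

\emph{The lower bound on $\alpha$.} For real $w$, the Cameron--Martin formula gives $m(w)=\E\max_x[A(x)+2wx+S(0,x)]$. Let $\psi(x)$ be $x$ truncated to $[-r,r]$. Let $\tilde m(w)$ be the same expectation with $2w\psi(x)$ in place of $2wx$. Both $\psi$ and $x-\psi$ are odd and nondecreasing. So monotonicity of the maximizer and symmetry give $m(1)\ge\tilde m(1)$.

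The variable $\zeta=(A(r)-A(-r))/2r$ is Gaussian with variance $1/r$, and it is independent of $A-\zeta\psi$. So $\tilde m(w)=\E f(2w+\zeta)$ for an even convex function $f$. By (c) and (d), $f'(C/\sqrt r)\ge r/4$. Hence $\tilde m''\ge cr^{3/2}$ on $[0,1]$, and $\alpha\ge cr^{3/2}$.

\emph{The mean of the determinant.} A determinant is affine in rank-one directions. We show that $\cK_s(B')$ fluctuates almost only in such directions.

Let $B^0(x)=\max_{|y-x|\le b}B(y)$, so that $|B'-B^0|\le d$ on their common support. Reveal the slab in vertical strips of width $b$, and let $\mathcal D_j$ be the resulting martingale increments of $\cK_s(B')$. Resampling strip $j$ changes $B'$ only on an interval $J_j$ of length $7b$.

The change in the kernel comes from paths $Y$ that stay above one of the two barriers and touch the other in $J_j$. Their $\nu$-measure is at most
\[
p_j=2d\ \P\big(\max_{J_j}(A+B^0)\ge\max(A+B^0)-2d\big).
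\]
Add to $A$ a bump that equals $3d$ on $J_j$ and vanishes at distance $d^2$ from it. The bump has bounded Cameron--Martin norm. On the event above, it forces every maximizer to lie within $d^2$ of $J_j$. By H\"older's inequality, $\sum_jp_j\le Cd\,r^{-2\kappa}$, and hence $\sum_jp_j^2\le Cd^2r^{-2\kappa}$.

Paths that oscillate by more than $d$ on $J_j$ contribute $\approx0$. The others are within $2d$ of $\max_{J_j}B^0$ at both ends of $J_j$. Condition on $Y$ in $J_j$. Its two outer parts are then independent Brownian motions, each conditioned to stay above a barrier. Such a process is stochastically increasing in its starting point and in its barrier, and it commutes with vertical shifts. So all the processes that arise on one side can be coupled to end within $Cd$ of each other. They are also dominated by the process started at $K+2$ and conditioned to stay above $K+1$. Therefore
\[
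\mathcal D_j\approx\int v\otimes v'\ d\mu_j,\qquad|\mu_j|\le p_j,
\]
where $v$ and $v'$ range over bounded sets of diameter $O(d)$.

Consider the second derivative of the determinant in the directions $v_1\otimes v_1'$ and $v_2\otimes v_2'$. It is a bounded multilinear form, alternating in $(v_1,v_2)$ and in $(v_1',v_2')$. So the second derivative in the direction $\mathcal D_j$ is $O(d^2p_j^2)$. By Taylor's formula along the martingale,
\[
\E\det\big(1-\cK_0-\cK_s(B')\big)=\det\big(1-\cK_0-\E\cK_s(B')\big)+O(d^4r^{-2\kappa}).
\]
With \eqref{eq:mean}, this proves the lemma.
\end{proof}

\subsection{Conclusion of the proof}

Let $B$ be a Lipschitz profile, and let $\mathsf h_t$ be its evolution under $\cM$. Starting from $B$, apply $N$ consecutive truncated slabs. Initially and after each slab, cut the profile to $[-R,R]$ and cap it at $K$. Call the result $B_N$. Cutting and capping can only increase $\mathsf Q_s$. So if $N\alpha$ is bounded, Lemma \ref{lem:step} gives
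\[
\E\,\mathsf Q_s(B_N)\ge\mathsf Q_{s+N\alpha}(B)-O(r^{1/2-6\kappa}).
\]

Suppose also that $N\e$ is bounded. The increments of the true solution lie between those of two solutions $A^{\pm\theta}$, with $\theta=O(1/H_n)$. By (b), (c) and \eqref{eq:reg}, with probability close to one for large $R$ and $K$, the truncations do not reduce the weights of its optimal paths to the points $x_i$. So $B_N(x_i)$ is at least the true value.

Also, the KPZ fixed point at time $s$ is at least $B_N(x_i)+\cL(x_i,0;x_i,s)$ at $x_i$. Let $\e\to0$ with $N\e\to t$ and $N\alpha\to t'$, and then let $s\to0$. We obtain, at continuity points,
\begin{equation}\label{eq:dom}
\P(\mathsf h_t(x_i)\le g_i\ \forall i)\ \ge\ \P(\mathfrak h_{t'}(x_i)\le g_i\ \forall i).
\end{equation}

Pass to a sequence along which $\alpha_\e/\e\to a_*\in[0,\infty]$. If $a_*=\infty$, then \eqref{eq:dom} holds with $t=0$ and $t'=1$. This is false for $B\equiv0$ and $g<0$. If $a_*=0$, then it holds with $t=1$ and $t'=0$, contradicting Lemma \ref{lem:tail}. So $0<a_*<\infty$, and \eqref{eq:dom} holds with $t'=a_*t$. By approximation on compact sets, it extends to all continuous $B$ of at most linear growth.

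Thus $\max_i(\mathsf h_t(x_i)-g_i)$ is stochastically dominated by $\max_i(\mathfrak h_{a_*t}(x_i)-g_i)$. For Brownian $B$, these two variables have the same mean, because both evolutions preserve Brownian increments and have zero mean growth. Hence \eqref{eq:dom} is an equality for almost every Brownian path $B$.

Both evolutions are $1$-Lipschitz in the sup norm. With high probability, both depend only on a compact window of the initial profile. Brownian motion has full support, so equality holds for every continuous $B$ of at most linear growth. By a further approximation, it holds for every $B$ with finite support. The characterization of \cite{DZ}, recalled in Section 2, now identifies $\cM$. \qed

\end{document}
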